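\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\wt}{\widetilde}

\title[Layering in the semi-infinite Ising model]{Layering in the semi-infinite Ising model:\\ infinitely many transitions beyond the perturbative regime}
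\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Ising model in a half-space of $\Z^d$, $d\ge3$, with a wall of minus spins, a summable substrate potential and a bulk field $\lambda>0$. We prove that, as $\lambda\downarrow0$, the film of minus phase on the wall grows through an infinite sequence of first order transitions, each adding exactly one layer. The result holds at all temperatures up to, and strictly beyond, the critical temperature of the $(d-1)$-dimensional model. This extends results known at very low temperature for short range substrates. As a by-product, the three-dimensional Ising model has non-translation-invariant Gibbs states strictly above the critical temperature of the square lattice.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge3$, $D=d-1$ and $\N=\{1,2,\dots\}$. The sites $(x,z)\in\Z^D\times\N$ with a given height $z$ form the $z$-th \emph{layer}, and layer $0$ is a wall of minus spins. The semi-infinite Ising model is specified by the formal weight
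\begin{equation}\label{eq:model}
\exp\Big[\beta\sum_{p\sim q}\sigma_p\sigma_q+\sum_{(x,z)\in\Z^D\times\N}\big(\lambda-v(z)\big)\sigma_{x,z}\Big],\qquad \sigma_{x,0}=-1 .
\end{equation}
The first sum runs over nearest neighbor bonds, those touching the wall included. Here $\beta>0$ is the inverse temperature and $\lambda\ge0$ is the bulk field. The \emph{substrate potential} $v:\N\to[0,\infty)$ is assumed throughout to be nonincreasing and summable. We write $\mu^+_\lambda$ and $\mu^-_\lambda$ for the maximal and minimal Gibbs states, and $m^\pm_\lambda(z)$ for their magnetizations in layer $z$. The critical point and the spontaneous magnetization of the Ising model on $\Z^k$ are denoted by $\beta_c(k)$ and $m^*_k(\beta)$.

Three potentials have received particular attention. The case $v=0$ is the plain minus boundary condition. The case $v(z)=h\ind_{z=1}$ adds a boundary field. The case $d=3$, $v(z)=cz^{-3}$ is the lattice gas with van der Waals attraction used by de Oliveira and Griffiths \cite{dOG} to describe multilayer adsorption.

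For $\beta>\beta_c(d)$ and $\lambda>0$ the bulk is in the plus phase, while the wall carries a film of minus phase which thickens as $\lambda\downarrow0$. It has been expected since \cite{dOG,PSW,Huse} that, below the roughening temperature, the film grows by infinitely many first order \emph{layering transitions}; see \cite[Section 3.1]{IV} for a review. Table \ref{tab} lists the rigorous results known to us. The earlier ones all require a very low temperature, and we know of none for long range substrates. The closest to the present work is Basuev's theorem \cite{Ba}, which rests on cluster expansions.

\begin{table}[h]
\centering
\caption{Layering transitions as $\lambda\downarrow0$.}\label{tab}
\begin{tabular}{|l|l|l|l|}
\hline
Model & Substrate & Temperature & Transitions\\ \hline
Ising \cite{FP} & boundary field & very low & the first one\\
Solid-on-solid \cite{DM,CM,LM} & hard wall & very low & all\\
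Ising \cite{Ba} & boundary field & very low & all\\
Ising, Theorem \ref{th:main} & any $v$ as above & $\beta\ge\beta_0$ & all but finitely many\\ \hline
\end{tabular}
\end{table}

Given $\kappa>0$, say that a state $\mu$ has a \emph{film of $n$ layers} if, for all $x$,
\[
\mu(\sigma_{x,z})\le-\kappa\quad\text{for }z\le n,\qquad\qquad \mu(\sigma_{x,z})\ge\kappa\quad\text{for }z>n .
\]

\begin{maintheorem}\label{th:main}
Let $d\ge3$. There exists $\beta_0<\beta_c(d-1)$ such that, for every $\beta\ge\beta_0$, the following holds with some $\kappa>m^*_{d-1}(\beta)$. For every substrate potential $v$ there are $n_0\in\N$ and fields $\lambda_{n_0}>\lambda_{n_0+1}>\dots>0$, with $n\lambda_n\to0$, such that for all $n\ge n_0$:
\begin{enumerate}
\item if $\lambda_{n+1}<\lambda<\lambda_n$, then every Gibbs state has a film of $n$ layers;
\item at $\lambda=\lambda_n$, the state $\mu^-_\lambda$ has a film of $n$ layers and the state $\mu^+_\lambda$ has a film of $n-1$ layers.
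\end{enumerate}
\end{maintheorem}

In particular, the magnetization of layer $n$ jumps at $\lambda_n$ by more than $2m^*_{d-1}(\beta)$. Moving the origin to the top of the film gives the following.

\begin{corollary}\label{cor}
There exists $\beta_0<\beta_c(2)$ such that, for all $\beta\ge\beta_0$, the zero field Ising model on $\Z^3$ has a Gibbs state which is not translation invariant.
\end{corollary}

Van Beijeren \cite{vB} obtained such states for $\beta>\beta_c(d-1)$. For $d\ge4$, Jiang and Lang \cite{JL} recently reached all $\beta>\beta_c(d)$. For $d=3$ we have not found an improvement of van Beijeren's range in the literature.

We do not reach the conjectured roughening point. The theorem also says nothing about the first $n_0$ layers, and it does not assert uniqueness of the Gibbs state between consecutive values $\lambda_n$.

The picture behind Theorem \ref{th:main} is simple. When the top of the film is near layer $n$, the spins of that layer decide whether the film has $n-1$ or $n$ layers. They interact at least as strongly as a $D$-dimensional Ising model, and the rest of the system acts on them like a weak field. A proof therefore needs two facts: a) when $n\lambda$ is small, the magnetization of layer $n$ avoids an interval around zero; b) as $\lambda$ decreases the layers do change sign, one at a time, and at fields with $n\lambda$ small.

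For b) we adapt the monotonicity argument of Caputo, Martinelli and Toninelli \cite[Section 4]{CMT2}, which originates in \cite{CMT1}. They displace one step of a staircase boundary condition by one unit. The two boundary conditions are compared by interpolation and the FKG inequality, and the comparison is closed by a vertical translation and a reflection. We displace the wall instead; see Theorem \ref{th:mon}. The same theorem supplies the dense set of uniqueness points at which a) is proved.

For a) we use the reflection of van Beijeren \cite{vB}. It is not a symmetry of \eqref{eq:model}, but in a random-cluster representation the asymmetry amounts to conditioning on an event of cost at most $4n\lambda$ per column. Such a conditioning is barely visible locally, by a count of pivotal boxes in the spirit of \cite{AKN}. Reflection positivity then turns local order into long range order. For $d=3$ this is a forbidden gap argument as in \cite{BK}. For $d\ge4$ it is the infrared bound applied to columns of spins, as in \cite{JL}. The gain beyond $\beta_c(d-1)$ is an enhancement argument of the type introduced in \cite{AG}.

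Section \ref{sec:prelim} sets up the representation and its two basic estimates. Fact a) is proved in Section \ref{sec:gap}, and the monotonicity property in Section \ref{sec:mon}. Section \ref{sec:proof} locates the transitions and completes the proof.

\section{Reflection, random clusters and domination}\label{sec:prelim}

\subsection{Basic facts}\label{sec:basic}
A \emph{layered model} is an Ising model with coupling $\beta$ on $\Z^D\times I$, where $I=\{1,\dots,N\}$ or $I=\N$, with a field $b(z)\in\R$ in layer $z$. Walls are absorbed into $b$, so that \eqref{eq:model} is an example.

We use the following consequences of the FKG inequality; see \cite[Chapters 3 and 6]{FV}. The limits $\mu_b^\pm$ with plus and minus boundary conditions exist, are extremal, and are invariant under horizontal translations. Every Gibbs state lies between them in the stochastic order $\preceq$, and they coincide if and only if their layer magnetizations $m_b^\pm(z)$ do. Both increase with $b$, where freezing layer $z$ to $\pm1$ counts as $b(z)=\pm\infty$. For \eqref{eq:model}, the function $\lambda\mapsto m^+_\lambda(z)$ is right continuous and $\lambda\mapsto m^-_\lambda(z)$ is left continuous.

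Let $\T=(\Z/L\Z)^D$ with $L$ even. Let $\mu_L$ be the model \eqref{eq:model} on $\T\times\{1,\dots,L\}$, with free boundary condition on top. We call $\lambda$ \emph{regular} if $\mu_\lambda^+=\mu_\lambda^-$. In that case $\mu_L$ converges to the unique Gibbs state $\mu_\lambda$, which is mixing under horizontal translations. Its magnetizations are written $m_\lambda(z)$.

\subsection{Folding about a layer}\label{sec:fold}
For the rest of this section assume that
\begin{equation}\label{eq:range}
n\ge3,\qquad L>2n,\qquad 0<\lambda\le1,\qquad v(n-1)\le1 .
\end{equation}
For $x\in\T$ and each \emph{level} $j\in\{0,\dots,n-1\}$ set
\[
s_{x,j}=\tfrac12(\sigma_{x,n+j}+\sigma_{x,n-j}),\qquad t_{x,j}=\tfrac12(\sigma_{x,n+j}-\sigma_{x,n-j}).
\]
Exactly one of the two variables is nonzero. At level $0$ we have $s_{x,0}=\sigma_{x,n}$ and $t_{x,0}=0$. Let $\zeta$ consist of $t$ and of the spins in the layers $z\ge2n$.

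We define a graph $G_\zeta$ with couplings $J_e$. Its vertices are the points $(x,j)$ with $t_{x,j}=0$, together with two ghosts $\fg^+,\fg^-$ carrying the spins $+1,-1$. Nearest neighbors are joined by an edge, with $J_e=\beta$ if both are at level $0$ and $J_e=2\beta$ otherwise. Each vertex $(x,j)$ is also joined to $\fg^\pm$, with couplings
\[
\begin{array}{lll}
J^+=\lambda, & J^-=v(n), & \text{if } j=0,\\[3pt]
J^+=2\lambda,\quad & J^-=v(n+j)+v(n-j)+\beta(1-\sigma_{x,2n})\ind_{j=n-1},\quad & \text{if } j\ge1 .
\end{array}
\]
Substituting $\sigma_{x,n\pm j}=s_{x,j}\pm t_{x,j}$ in \eqref{eq:model}, the weight of a configuration becomes
\[
W(\zeta)\exp\Big[\sum_{e=pq\in G_\zeta}J_e\,s_ps_q\Big],
\]
where $W$ collects the terms not involving $s$. The last term of $J^-$ comes from the bonds to the wall and to layer $2n$, since
\[
\beta\sigma_{x,2n}(s+t)-\beta(s-t)=-\beta(1-\sigma_{x,2n})\,s+\beta(1+\sigma_{x,2n})\,t .
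\]
All couplings are nonnegative, and those attached to $\fg^+$ add up to at most $2n\lambda L^D$.

For a set $\omega$ of \emph{open} edges of $G_\zeta$, let $k(\omega)$ be the number of clusters containing no ghost. Define the probability measure
\begin{equation}\label{eq:phi}
\phi(\zeta,\omega)\;\propto\;W(\zeta)\,2^{k(\omega)}\prod_{e\in G_\zeta}e^{-J_e}\prod_{e\in\omega}\big(e^{2J_e}-1\big).
\end{equation}
Let $\cD$ be the event that no open path joins $\fg^+$ to $\fg^-$, and put $Q=\phi(\,\cdot\mid\cD)$. The Edwards--Sokal expansion \cite[Section 1.4]{Gr} gives the following way to sample $\mu_L$. Draw $(\zeta,\omega)$ from $Q$, set $s=\pm1$ on the cluster of $\fg^\pm$, and give independent fair signs to the other clusters.

Under $\phi$, an edge $e$ is closed with conditional probability at least $e^{-2J_e}$, given $\zeta$ and the other edges. Closing all edges at $\fg^+$ ensures $\cD$, so
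\begin{equation}\label{eq:cost}
\phi(\cD)\ge e^{-4n\lambda L^D}.
\end{equation}
By Jensen's inequality, every random variable $Y$ then satisfies
\begin{equation}\label{eq:entropy}
Q(Y)\le\log Q(e^Y)\le\log\phi(e^Y)+4n\lambda L^D .
\end{equation}

Let $B_R=[-R,R]^D\cap\Z^D$, viewed as a subset of $\T$. Let $\cX_R$ be the event that $B_R\times\{0\}$ contains both a site connected to $\fg^+$ and a site connected to $\fg^-$. The sampling rule shows that, for $x,y\in B_R$,
\begin{equation}\label{eq:corr}
\mathbb E\big[\sigma_{x,n}\sigma_{y,n}\mid\zeta,\omega\big]\;\ge\;\ind\{(x,0)\leftrightarrow(y,0)\text{ in }\omega\}-\ind_{\cX_R}.
\end{equation}

\subsection{Domination}
The \emph{detour} of an edge $e=xy$ of $\T$ is the path $(x,0),(x,1),(y,1),(y,0)$. Set $\wt\omega_e=1$ if the level $0$ bond $e$ is open, or if all three bonds of its detour are present and open. Otherwise set $\wt\omega_e=0$. Note that $\wt\omega_e=1$ forces $\sigma_{x,n}=\sigma_{y,n}$.

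\begin{lemma}\label{lem:dom}
There is $c=c(\beta,d)>0$, bounded below on compact sets of $\beta$, with the following property. Define $\beta'$ by $e^{2\beta'}=e^{2\beta}+c$. Let $\varphi_R$ be the random-cluster measure on $B_R$ with $q=2$, $p=1-e^{-2\beta'}$ and free boundary condition. Then under $\phi$, conditionally on $\wt\omega$ outside $B_R$, the restriction of $\wt\omega$ to $B_R$ stochastically dominates $\varphi_R$.
\end{lemma}

\begin{proof}
Fix $e=xy$ and the values $\wt\omega_f$, $f\ne e$. For $i=0,1$, let $\Omega_i$ be the set of pairs $(\zeta,\omega)$ with these values and with $\wt\omega_e=i$. We construct two maps from $\Omega_0$ to $\Omega_1$.

The first map opens the level $0$ bond $e$. It is injective and multiplies the weight \eqref{eq:phi} either by $e^{2\beta}-1$ or by half that number. The factor is $e^{2\beta}-1$ whenever $x$ and $y$ are joined by a $\wt\omega$-open path avoiding $e$.

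The second map sets $t=0$ at $(x,1)$ and $(y,1)$, declaring closed any edge so created. It then opens the three bonds of the detour of $e$. Finally, it closes the level $1$ bond above each $f\ne e$ that touches $e$ and has $\wt\omega_f=0$. If $\wt\omega_f=1$, no bond used by $f$ gets closed. If $\wt\omega_f=0$, the detour of $f$ stays blocked. So the image lies in $\Omega_1$. A bounded number of variables is modified, and by \eqref{eq:range} the couplings and fields involved are bounded. Hence the image has $\phi$-measure at least $c\,\phi(\Omega_0)$, with $c$ as in the statement.

The two images are disjoint, because the detour of $e$ is open only in the second. Therefore $\phi(\Omega_1)/\phi(\Omega_0)$ is always at least $(e^{2\beta'}-1)/2$, and it is at least $e^{2\beta'}-1$ if $x$ and $y$ are joined in $\wt\omega$ off $e$. These are the conditional odds of an edge under $\varphi_R$. The single edge form of Holley's theorem \cite[Theorem 4.8]{GHM} concludes the proof.
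\end{proof}

We can now fix the constants of Theorem \ref{th:main}. Since $\beta_c(d)<\beta_c(D)$ \cite{AG}, we may choose $\beta_0\in(\beta_c(d),\beta_c(D))$ such that $\beta'>\beta_c(D)$ for all $\beta\ge\beta_0$. The spontaneous magnetization is strictly increasing beyond the critical point. For $\beta\ge\beta_0$ we can therefore choose $\kappa$ with
\begin{equation}\label{eq:kappa}
m^*_D(\beta)<\kappa<m',\qquad\text{where } m':=m^*_D(\beta').
\end{equation}

\subsection{Local effect of the conditioning}

\begin{lemma}\label{lem:local}
For every $R$ there is $C_R=C_R(\beta,d)$ such that, if $L$ is a multiple of $2R+2$, then
\[
Q(\cA)\ge\varphi_R(\cA)-C_R\sqrt{n\lambda}\qquad\text{and}\qquad Q(\cX_R)\le C_R\sqrt{n\lambda},
\]
where $\cA$ is any increasing event depending on $\wt\omega$ in $B_R$.
\end{lemma}

\begin{proof}
Place $N=(L/(2R+2))^D$ pairwise non-adjacent translates of $B_R$ at level $0$, and put $\theta=\sqrt{n\lambda}$. Recall that $Q$ is invariant under horizontal translations.

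Let $a=\varphi_R(\cA)$, and let $S$ count the boxes in which the translate of $\cA$ occurs. By Lemma \ref{lem:dom}, under $\phi$ the variable $S$ dominates a binomial variable with parameters $N$ and $a$. Hoeffding's lemma gives $\log\phi(e^{\theta(aN-S)})\le N\theta^2$. By \eqref{eq:entropy},
\[
\theta N\big(a-Q(\cA)\big)\le N\theta^2+4\theta^2(2R+2)^DN,
\]
which is the first bound.

For the second, we realize $\phi$ with spins. Given $\zeta$, sample the Ising model on $G_\zeta$ with \emph{both} ghosts equal to $+1$. Independently, mark each edge with probability $1-e^{-2J_e}$. The open edges are the marked edges whose endpoints agree. Thus $\cD$ fails exactly when a path of marked edges and plus spins joins the two ghosts.

The \emph{state} of a box consists of its spins and of the marks of the edges with both endpoints in it. Let $\cG$ be generated by $\zeta$ and by all the remaining spins and marks. Given $\cG$, the states of the boxes are independent. Let $Y_i$ be the indicator that box $i$ is \emph{full}, meaning that all its spins are plus and all its edges are marked. Then $p_i:=\phi(Y_i=1\mid\cG)\ge p_0$ for some $p_0=p_0(R,\beta,d)>0$.

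Let $\cP_i$ be the event that $\cD$ fails once box $i$ is made full. This event does not depend on the state of box $i$. Making a box full destroys no path of marked edges and plus spins. Hence $\cP_i^c\subset\cD$, and $\cP_i$ contains the translate of $\cX_R$ to box $i$. By conditional independence, $\phi\big((p_i-Y_i)\ind_{\cP_i^c}\big)=0$. On $\cP_i\cap\cD$ we have $Y_i=0$. It follows that
\[
Q(p_i-Y_i)=Q\big(p_i\ind_{\cP_i}\big)\ge p_0\,Q(\cX_R).
\]
Hoeffding's lemma, applied conditionally on $\cG$, gives $\log\phi\big(e^{\theta\sum_i(p_i-Y_i)}\big)\le N\theta^2$. Using \eqref{eq:entropy} once more,
\[
\theta Np_0\,Q(\cX_R)\le N\theta^2+4\theta^2(2R+2)^DN. \qedhere
\]
\end{proof}

\section{A gap for the layer magnetization}\label{sec:gap}

\begin{proposition}\label{prop:gap}
Let $\beta\ge\beta_0$ and let $\kappa$ be as in \eqref{eq:kappa}. There is $\varepsilon_0\in(0,1)$ such that, if $n\ge3$, $v(n-1)\le1$ and $\lambda\in(0,\varepsilon_0/n]$ is regular, then
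\[
|m_\lambda(n)|\ge\kappa .
\]
\end{proposition}

In both cases below, $\delta>0$ is a small number depending only on $\kappa$ and $m'$. The scales $K$ and $R$ are chosen next, independently of $n$, $\lambda$ and $v$, and $\varepsilon_0$ is chosen last.

\subsection{The case $d\ge4$}
Regard each column as a vector spin $S_x$, so that neighboring columns interact through $\beta\,S_x\cdot S_y$. The infrared bound \cite{FSS} gives
\[
\mu_L\Big[\Big(\sum_{x\in\T}f_x\,\sigma_{x,n}\Big)^2\Big]\le\beta^{-1}\langle f,(-\Delta)^{-1}f\rangle\qquad\text{whenever }\sum_xf_x=0,
\]
where $\Delta$ is the graph Laplacian of $\T$. Let $M_y$ be the average of $\sigma_{x,n}$ over $x\in y+B_K$. Apply the bound to $M_0-M_y$, let $L\to\infty$, and then let $y\to\infty$. Since $D\ge3$ and $\mu_\lambda$ is mixing, we obtain
\[
\mu_\lambda(M_0^2)-m_\lambda(n)^2\le C(\beta,d)\,K^{2-D}.
\]
Choose $K$ so that the right side is at most $\delta$.

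As $R\to\infty$, the probability $\varphi_R(x\leftrightarrow y)$ converges to the free two-point function on $\Z^D$ at $\beta'$. This coincides with the two-point function of the plus state \cite{Bo}, and is therefore at least $m'^2$. Choose $R\ge K$ with $\varphi_R(x\leftrightarrow y)\ge m'^2-\delta$ for all $x,y\in B_K$. A connection in $\wt\omega$ is also a connection in $\omega$. So \eqref{eq:corr} and Lemma \ref{lem:local} give $\mu_\lambda(M_0^2)\ge m'^2-\delta-2C_R\sqrt{n\lambda}$. Hence
\[
m_\lambda(n)^2\ge m'^2-2\delta-2C_R\sqrt{\varepsilon_0},
\]
which is at least $\kappa^2$ for $\delta$ and $\varepsilon_0$ small. \qed

\subsection{The case $d=3$}
The \emph{halves} of $B_K$ are its intersections with the four closed coordinate half-planes. Set $\chi_0=\pm1$ if each half is crossed in its long direction by a nearest neighbor path of sites $x$ with $\sigma_{x,n}=\pm1$. Otherwise set $\chi_0=0$. For $y\in\Z^2$, define $\chi_y$ in the same way from the block $Ky+B_K$, and call $y$ \emph{bad} if $\chi_y=0$.

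A horizontal and a vertical crossing of a rectangle must meet. Hence $\chi_y$ is well defined. Since the blocks of two neighbors $y,y'$ share a half, we also get $\chi_y\chi_{y'}\ne-1$.

Let $\cA$ be the event that each half of $B_K$ is crossed in its long direction by a $\wt\omega$-open path. Let $\cC$ be the event that the origin is joined to $\partial B_K$ in $\wt\omega$. On $\cA$, the four crossings lie in one cluster, whose spin is $\chi_0$. On $\cA\cap\cC$, this cluster contains the origin. We claim that, as $K\to\infty$,
\begin{equation}\label{eq:planar}
\epsilon_K:=1-\varphi_{2K}(\cA)\to0,\qquad \liminf_{K}\varphi_{2K}(\cC)\ge m'.
\end{equation}
Indeed, the planar dual of $\varphi_{2K}$ is a subcritical random-cluster measure. In it, the probability that the center of a wired box of radius $r$ is connected to the boundary decays exponentially in $r$ \cite{DRT}. If $\cA$ fails, a dual path of diameter at least $K$ meets $B_K$; this gives the first limit. Next, if the origin is joined to $\partial B_r$ but not to $\partial B_K$, then a dual circuit of diameter at least $r$ surrounds it in $B_K$. This has probability at most $Ce^{-cr}$, uniformly in $K$. Since $\lim_K\varphi_{2K}(0\leftrightarrow\partial B_r)\ge m'$, the second bound follows.

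Take $L$ to be a multiple of $12K$ and of $4K+2$.

\smallskip
\emph{Step 1: bad blocks are sparse.} Split the sites $y$ into four classes according to their residue modulo $2\Z^2$. The blocks of one class tile $\T$, and there are $(L/2K)^2$ of them. Select one ninth of these blocks, at spacing $6K$, so that the concentric translates of $B_{2K}$ are disjoint. By \eqref{eq:cost} and Lemma \ref{lem:dom},
\[
\mu_L(\text{all sites of the class are bad})\le e^{4n\lambda L^2}\epsilon_K^{(L/6K)^2}\le\fz^{(L/2K)^2},
\qquad \fz:=e^{16\varepsilon_0K^2}\epsilon_K^{1/9}.
\]
The measure $\mu_L$ is reflection positive for reflections in vertical planes through sites, and badness is invariant under the reflections of a block. The chessboard estimate \cite{FILS} therefore shows that any $k$ given sites of one class are all bad with probability at most $\fz^{k}$. We will have $\fz\le1$. Selecting the best represented class and letting $L\to\infty$, we find for every finite $Y\subset\Z^2$ that
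\begin{equation}\label{eq:chess}
\mu_\lambda(\text{all }y\in Y\text{ are bad})\le\fz^{|Y|/4}.
\end{equation}

\smallskip
\emph{Step 2: the sign is almost deterministic.} If $\chi_0\chi_y\neq1$, no nearest neighbor path of non-bad sites joins $0$ to $y$. Then one of three things happens: one of $0,y$ is bad; one of them is surrounded by a $*$-circuit of bad sites; or there is an infinite $*$-path of bad sites. By \eqref{eq:chess} and the Peierls count, there is $\fz_0=\fz_0(\delta)<1$ such that $\fz\le\fz_0$ implies
\[
\mu_\lambda(\chi_0\chi_y\ne1)\le\delta\qquad\text{for all }y .
\]
Letting $y\to\infty$ and using mixing, we get $\mu_\lambda(\chi_0)^2\ge1-2\delta$. If $\iota$ denotes the sign of $\mu_\lambda(\chi_0)$, then
\begin{equation}\label{eq:iota}
\mu_\lambda\big(|\chi_0-\iota|\big)=1-|\mu_\lambda(\chi_0)|\le2\delta .
\end{equation}

\smallskip
\emph{Step 3: the magnetization follows the sign.} On $\cA$ we have $\chi_0=\sigma_{y,n}$, where $y$ is a site of the crossing cluster chosen as a function of $(\zeta,\omega)$. By \eqref{eq:corr} and Lemma \ref{lem:local},
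\begin{align*}
\mu_L(\sigma_{0,n}\chi_0)&\ge Q(\cA\cap\cC)-Q(\cX_{2K})-Q(\cA^c)\\
&\ge\varphi_{2K}(\cC)-2\epsilon_K-4C_{2K}\sqrt{\varepsilon_0}.
\end{align*}
Using \eqref{eq:planar}, choose $K$ with $\varphi_{2K}(\cC)-2\epsilon_K\ge m'-\delta$ and $\epsilon_K^{1/9}\le\fz_0/2$. Then choose $\varepsilon_0$ with $\fz\le\fz_0$ and $4C_{2K}\sqrt{\varepsilon_0}\le\delta$. Letting $L\to\infty$ and using \eqref{eq:iota}, we obtain $\iota\,m_\lambda(n)\ge m'-4\delta$. This is at least $\kappa$ for $\delta$ small. \qed

\section{A monotonicity property}\label{sec:mon}

The next result is the counterpart, for a wall, of the staircase inequality \cite[Theorem 4.2]{CMT2} and \cite[Theorem 4.1]{CMT1}. It holds at all temperatures. Part (2) is a form of complete wetting, which for boundary fields goes back to \cite{FP}.

\begin{theorem}\label{th:mon}
For every $\beta>0$ and $z\ge1$:
\begin{enumerate}
\item $m^+_\lambda(z)\le m^-_\lambda(z+1)$ for all $\lambda>0$;
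\item $m_0^+(z)\le0$;
\item all but countably many $\lambda>0$ are regular.
\end{enumerate}
\end{theorem}

Part (1) compares the \emph{maximal} state with a translate of the \emph{minimal} one. It makes both profiles nondecreasing in $z$, and it prevents two layers from flipping at the same field. We obtain all three parts by moving a wall continuously and stopping at a position where the Gibbs state is unique. The next lemma, a half-space version of an argument of Lebowitz and Martin-L\"of \cite{LML}, provides such positions.

\begin{lemma}\label{lem:interp}
Consider a layered model with field $b$ on $I$. If $I=\N$, assume that $b(z)$ has a positive finite limit as $z\to\infty$. Fix $z_0\in I$, and let $b_g=b+g\ind_{z=z_0}$. Then $b_g$ has a unique Gibbs state for all but countably many $g\in\R$.
\end{lemma}

\begin{proof}
We first show that, for $g>0$,
\begin{equation}\label{eq:order}
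m^+_b(z_0)\le m^-_{b_g}(z_0).
\end{equation}
Let $\Lambda=[1,L]^D\times[1,M]$ with $M\ge z_0$, where $M=\max I$ if $I$ is finite. Let $X$ be the sum of the spins of $\Lambda$ in layer $z_0$. Write $\nu^\pm=\mu_b^\pm$, and let $\wt\nu^\pm$ be these measures tilted by $e^{gX}$. They are the plus and minus states obtained by adding the field $g$ on that part of layer $z_0$. Hence
\[
\nu^-\preceq\wt\nu^+\preceq\mu^+_{b_g},\qquad \wt\nu^-\preceq\mu^-_{b_g}.
\]
Jensen's inequality gives
\begin{equation}\label{eq:ends}
gL^Dm_b^+(z_0)\le\log\nu^+(e^{gX}),\qquad \log\nu^-(e^{gX})\le g\,\wt\nu^-(X)\le gL^Dm^-_{b_g}(z_0).
\end{equation}

Let $\psi(\xi)$ be the logarithm of the expectation of $e^{gX}$ in $\Lambda$, with field $b$ and boundary condition $\xi$. Flipping one spin of the outer boundary $\partial\Lambda$ changes $\psi$ by at most $4\beta$. By the DLR equations, $\nu^\pm(e^{gX})=\nu^\pm(e^\psi)$, and outside $\Lambda$ the measure $\wt\nu^+$ is the tilt of $\nu^+$ by $e^\psi$. Using Jensen's inequality and then a monotone coupling of $\nu^-$ and $\wt\nu^+$,
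\begin{align*}
\log\nu^+(e^{gX})-\log\nu^-(e^{gX})&\le\wt\nu^+(\psi)-\nu^-(\psi)\\
&\le2\beta\sum_{p\in\partial\Lambda}\big(\wt\nu^+(\sigma_p)-\nu^-(\sigma_p)\big)\\
&\le8\beta DML^{D-1}+2\beta\eta_ML^D .
\end{align*}
Here $\eta_M=0$ if $I$ is finite, and $\eta_M=m^+_{b_g}(M+1)-m^-_b(M+1)$ otherwise. Combining this with \eqref{eq:ends} and letting $L\to\infty$, we get
\[
g\big(m_b^+(z_0)-m^-_{b_g}(z_0)\big)\le2\beta\eta_M .
\]

Suppose $I=\N$, and let $\ell=\lim b(z)>0$. Fix $\epsilon>0$ and $r\in\N$. For large $M$, the number $\eta_M$ is at most the difference between two magnetizations at the center of a cube of radius $r$ in $\Z^d$: one with plus boundary condition and field $\ell+\epsilon$, the other with minus boundary condition and field $\ell-\epsilon$. Let $\epsilon\to0$ and then $r\to\infty$. The Gibbs state on $\Z^d$ in a nonzero field is unique \cite[Chapter 3]{FV}, so $\eta_M\to0$. This proves \eqref{eq:order}.

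The same argument applies with any $b_{g'}$ in place of $b$. Consequently $m^+_{b_g}(z_0)=m^-_{b_g}(z_0)$ at every continuity point of the monotone function $g\mapsto m^+_{b_g}(z_0)$. Fix such a $g$ and couple the plus and minus states monotonically. The conditional mean of a spin $\sigma_p$ given the others is strictly increasing in each neighboring spin. So if the two magnetizations agree at $p$, the coupled spins agree almost surely at every neighbor of $p$. The equality thus spreads to all layers, and the two states coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mon}]
(1) Add a field $-g<0$ to layer $1$ of \eqref{eq:model}, with $g$ chosen by Lemma \ref{lem:interp} so that the Gibbs state $\nu$ is unique. Viewing $\nu$ as a minus state, we have $\nu\preceq\mu^-_\lambda$. Now view $\nu$ as a plus state. Send $g$ to infinity, which freezes layer $1$ to minus, and lower the field in each layer $z\ge2$ from $\lambda-v(z)$ to $\lambda-v(z-1)$. Both operations decrease the state, and the result is $\mu^+_\lambda$ translated upwards by one unit. Hence
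\[
m^+_\lambda(z)\le\nu(\sigma_{0,z+1})\le m^-_\lambda(z+1).
\]

(2) Consider the slab of layers $1,\dots,2z$ in zero field, with a minus wall at height $0$ and a plus wall at height $2z+1$. Add a field $g>0$ to layer $2z$, chosen so that the Gibbs state $\nu$ is unique. Viewing $\nu$ as a plus state, we get $m_0^+(z)\le\nu(\sigma_{0,z})$. Viewing it as a minus state and sending $g$ to infinity, we get $\nu(\sigma_{0,z})\le\rho^-(\sigma_{0,z})$. Here $\rho^\pm$ are the plus and minus states of the slab $1,\dots,2z-1$ with the plus wall moved down to height $2z$. Reflection in layer $z$, followed by a spin flip, exchanges $\rho^+$ and $\rho^-$. Therefore
\[
\rho^-(\sigma_{0,z})=-\rho^+(\sigma_{0,z})\le-\rho^-(\sigma_{0,z}),
\]
so that $\rho^-(\sigma_{0,z})\le0$.

(3) Let $0<\lambda<\lambda'$. Add to layer $1$ of the model at $\lambda$ a field $g\in(0,\lambda'-\lambda)$ for which the Gibbs state $\nu$ is unique. Then $\mu^+_\lambda\preceq\nu\preceq\mu^-_{\lambda'}$. So every common continuity point of the monotone functions $\lambda\mapsto m^+_\lambda(z)$, $z\in\N$, is regular.
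\end{proof}

\section{The transitions}\label{sec:proof}

Define
\[
\lambda_n=\inf\{\lambda\ge0:\ m_\lambda^+(n)>0\}.
\]
This is finite, since $m_\lambda^+(n)\to1$ as $\lambda\to\infty$. To apply Proposition \ref{prop:gap} near $\lambda_n$ we need an a priori bound.

\begin{lemma}\label{lem:small}
If $\beta>\beta_c(d)$, then $n\lambda_n\to0$.
\end{lemma}

\begin{proof}
Write $m^*=m_d^*(\beta)>0$ and $\Lambda=[1,L]^D\times[1,L]$. Let $Z_\lambda$ be the partition function of \eqref{eq:model} in $\Lambda$, with plus boundary condition away from the wall. Let $Z'_\lambda$ be the same with a plus wall and with $v=0$. Then
\[
|\log(Z'_\lambda/Z_\lambda)|\le AL^D,\qquad A:=2\beta+\sum_zv(z).
\]
With obvious notation for the two expectations,
\[
\frac{d}{d\lambda}\log\frac{Z'_\lambda}{Z_\lambda}=\sum_{p\in\Lambda}\big(\langle\sigma_p\rangle'_\lambda-\langle\sigma_p\rangle_\lambda\big)\ge\sum_{p\in\Lambda}\big(m^*-\langle\sigma_p\rangle_\lambda\big)_+ ,
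\]
because the FKG inequality gives $\langle\sigma_p\rangle'_\lambda\ge\max\{m^*,\langle\sigma_p\rangle_\lambda\}$. Integrate over $\lambda\in(0,1)$, divide by $L^D$ and let $L\to\infty$. By Fatou's lemma,
\[
\int_0^1w(\lambda)\,d\lambda\le2A,\qquad\text{where } w(\lambda):=\sum_{z\ge1}\big(m^*-m^+_\lambda(z)\big)_+ .
\]
As $w$ is nonincreasing, it follows that $\lambda w(\lambda)\to0$ when $\lambda\downarrow0$.

If $0<\lambda<\lambda_n$, Theorem \ref{th:mon}(1) gives $m_\lambda^+(z)\le m^+_\lambda(n)\le0$ for all $z\le n$. Hence $w(\lambda)\ge nm^*$. On the other hand, $w(\epsilon/n)=o(n)$ for each fixed $\epsilon>0$. Therefore $\lambda_n\le\epsilon/n$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\beta\ge\beta_0$. By Lemma \ref{lem:small}, we can choose $n_0\ge3$ such that $v(n-1)\le1$ and $\lambda_n<\varepsilon_0/n$ for all $n\ge n_0$. Fix $n\ge n_0$. The regular values are dense by Theorem \ref{th:mon}(3). At those lying in $(0,\varepsilon_0/n)$, Proposition \ref{prop:gap} gives $|m_\lambda(n)|\ge\kappa$.

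As $\lambda\downarrow0$, we have $m^+_\lambda(n)\to m_0^+(n)$, and this limit is nonpositive by Theorem \ref{th:mon}(2). Hence $m_\lambda(n)\le-\kappa$ for all small regular $\lambda$, and so $\lambda_n>0$.

By the definition of $\lambda_n$, we have $m_\lambda(n)\le-\kappa$ at regular $\lambda\in(0,\lambda_n)$, and $m_\lambda(n)\ge\kappa$ at regular $\lambda\in(\lambda_n,\varepsilon_0/n)$. Monotonicity in $\lambda$ and one-sided continuity then give
\begin{align}
m^+_\lambda(n)&\le-\kappa\quad\text{for }\lambda<\lambda_n, & m^-_\lambda(n)&\ge\kappa\quad\text{for }\lambda>\lambda_n,\label{eq:off}\\
m^-_{\lambda_n}(n)&\le-\kappa, & m^+_{\lambda_n}(n)&\ge\kappa.\label{eq:on}
\end{align}
Applying Theorem \ref{th:mon}(1) to \eqref{eq:on}, we find
\begin{equation}\label{eq:next}
m^+_{\lambda_n}(n-1)\le-\kappa,\qquad m^-_{\lambda_n}(n+1)\ge\kappa .
\end{equation}
By left continuity, $m^-_\lambda(n+1)>0$ for $\lambda$ slightly below $\lambda_n$. Thus $\lambda_{n+1}<\lambda_n$.

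Finally, both profiles $m^\pm_\lambda(z)$ are nondecreasing in $z$, and every Gibbs state lies between $\mu^-_\lambda$ and $\mu^+_\lambda$. Assertion (1) follows from \eqref{eq:off} for the layers $n$ and $n+1$. Assertion (2) follows from \eqref{eq:on} and \eqref{eq:next}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $d=3$ and $v=0$, and translate $\mu^-_{\lambda_n}$ downwards by $n$ units. The wall recedes to infinity and $\lambda_n\to0$. So any weak limit point $\mu$ is a zero field Gibbs state on $\Z^3$. By Theorem \ref{th:main}(2), it satisfies $\mu(\sigma_{0,0})\le-\kappa$ and $\mu(\sigma_{0,1})\ge\kappa$.
\end{proof}

\end{document}
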